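\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=.9in]{geometry}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathrm{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}^{d-1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Shear-thinning Stokes droplets without slip]{Existence and stability for the Stokes flow of shear-thinning droplets with moving contact line and no slip}
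\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a droplet that moves over a solid plane under surface tension. The flow obeys the Stokes equations, the liquid adheres to the solid, and the contact angle has an arbitrary fixed value in $(0,\pi)$. For a Newtonian liquid the contact line cannot move in this model, which is the no-slip paradox. Gnann, Lienstromberg, and Nik recently showed that shear thinning removes the paradox in the one-dimensional lubrication approximation, for flow-behavior exponents $\alpha>2$ and small data. We prove that it does so for the Stokes equations themselves. For all $\alpha>1$ in two dimensions, and for $\alpha>2$ in three, we construct local solutions from droplets of arbitrary shape. Their free surface has a H\"older continuous normal and satisfies Young's law at every time. Solutions starting near a spherical cap are global, and their shape converges to the cap at an algebraic rate while the contact line advances or recedes. In two dimensions the range of $\alpha$ is sharp. The power law, Ellis' law, and Carreau's law are covered. The main tool is a monotonicity formula for time averages of the dissipation, which needs no regularity theory for the nonlinear Stokes system.
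\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting}
Consider a droplet $\Omega(t)$ in the half space $\R^d_+=\{x_d>0\}$, $d\ge2$, with free surface $\Gamma(t)$ and wetted region $B(t)\subset\partial\R^d_+$. The velocity $u$ and the pressure $P$ solve
\begin{subequations}\label{free}
\begin{align}
\dv\big(W'(\D u)-P\,\mathrm{Id}\big)=0,\quad \dv u&=0 &&\text{in }\Omega(t),\label{stokes}\\
u&=0 &&\text{on }B(t),\label{noslip}\\
\big(W'(\D u)-P\,\mathrm{Id}\big)n=-Hn,\quad V_n&=u\cdot n &&\text{on }\Gamma(t),\label{surface}\\
n\cdot e_d&=\cos\vartheta &&\text{on }\partial\Gamma(t).\label{young}
\end{align}
\end{subequations}
Here $\D u$ is the symmetric gradient, $n$ the outer unit normal, $H=\dv_\Gamma n$ the mean curvature, and $V_n$ the normal velocity of $\Gamma(t)$. Condition \eqref{young} is Young's law, which fixes the angle $\vartheta\in(0,\pi)$ along the contact line $\partial\Gamma(t)$.

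The rheology is given by a convex $C^1$ function $W\ge0$ on symmetric matrices such that, for some $c_W>0$,
\begin{equation}\label{W}
c_W|A|^p-c_W^{-1}\le W(A)\le c_W^{-1}|A|^p,\qquad p:=1+\tfrac1\alpha,\quad q:=\alpha+1 .
\end{equation}
Note that $p$ and $q$ are conjugate. The main example is the power law $W(A)=\frac1p|A|^p$ with flow-behavior exponent $\alpha>0$. It is Newtonian for $\alpha=1$ and shear-thinning for $\alpha>1$. For $\alpha>1$, condition \eqref{W} also holds for Carreau's law $W(A)=\frac1p((1+|A|^2)^{p/2}-1)$ and for Ellis' law, where $W$ is the Legendre transform of $\frac12|S|^2+\frac1q|S|^q$.

Huh and Scriven \cite{HS} observed that for $\alpha=1$ a moving contact line would dissipate energy at an infinite rate; see also \cite{DD,PS}. This no-slip paradox is usually avoided by replacing \eqref{noslip} with a slip condition. Shear thinning was proposed as an alternative in \cite{WS} and studied further in \cite{King,AG02,AG04}. These works use the lubrication approximation, which for the power law and $d=2$ formally reduces \eqref{free} to
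\begin{equation}\label{tfe}
h_t+\big(h^{\alpha+2}|h_{yyy}|^{\alpha-1}h_{yyy}\big)_y=0\quad\text{in }\{h>0\}.
\end{equation}
Gnann, Lienstromberg, and Nik \cite{GLN} constructed strong solutions of \eqref{tfe} with nonzero contact angle and moving contact line, for $\alpha>2$ and data close to a wedge. Our purpose is to resolve the paradox for \eqref{free} itself.

\subsection{Transformation onto a fixed domain: collar coordinates}\label{sec:chart}
A \emph{droplet} is a bounded connected Lipschitz domain $\Omega\subset\R^d_+$ whose free surface $\Gamma:=\overline{\partial\Omega\cap\R^d_+}$ is an embedded $C^1$ hypersurface with nonempty boundary $\partial\Gamma=\Gamma\cap\partial\R^d_+$, along which it is transversal to the substrate. We put $B:=\partial\Omega\setminus\Gamma$.

A \emph{chart} consists of a droplet $\hat\Omega$ with smooth free surface $M$, and a smooth embedding $\Lambda$ of $M\times[0,1]$ into the closure of $\hat\Omega$ such that
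\[
\Lambda(\omega,1)=\omega,\qquad \Lambda^{-1}(\partial\R^d_+)=\partial M\times[0,1].
\]
We use $(\omega,z)\in M\times[0,1]$ as coordinates. After reparametrizing $z$ for each $\omega$, we may assume $\d x=\d\mu(\omega)\,\d z$ with a smooth positive measure $\mu$. We equip $M$ with a metric whose volume measure is $\mu$. A \emph{profile} is a function $\rho\in C^1(M)$ with $0<\rho<1$. It defines the droplet
\[
\Omega_\rho:=\hat\Omega\setminus\Lambda(\{z\ge\rho(\omega)\})
\]
with free surface $\Gamma_\rho$ and wetted region $B_\rho$. Its volume is $\int_M\rho\,\d\mu$ up to an additive constant, and $|\Omega_\rho\triangle\Omega_{\tilde\rho}|=\|\rho-\tilde\rho\|_{L^1}$.

Every droplet is of this form. Indeed, a partition of unity provides, near $\Gamma$, a $C^1$ defining function $b$ that is negative in $\Omega$, and a smooth vector field $\mathsf v$ that is tangent to the substrate and satisfies $\mathsf v\cdot\nabla b>0$. Let $\eps$ be small and let $\tilde b$ be smooth with $\|\tilde b-b\|_{C^1}<\eps$. The flow of $2\eps\mathsf v/(\mathsf v\cdot\nabla\tilde b)$ carries $\{\tilde b=-\eps\}$ to $M:=\{\tilde b=\eps\}$ in unit time, and this defines $\Lambda$. Along each orbit $b$ has a positive derivative and changes sign. So $\Gamma$ is the graph of a profile, which is $C^2$ if $\Gamma$ is.

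\subsection{Gradient-flow formulation}
We write $j\rho:=(\rho,\nabla\rho)$ and $\zeta=(z,\xi)$. In local coordinates $\omega^i$ on $M$, define
\[
N(\omega,z,\xi):=\nabla_xz-\sum_{i=1}^{d-1}\xi_i\nabla_x\omega^i\quad\text{at }\Lambda(\omega,z),\qquad N_\rho:=N(\cdot,j\rho).
\]
The coarea formula gives $n\,\d\cH=N_\rho\,\d\mu$ on $\Gamma_\rho$. The kinematic condition in \eqref{surface} becomes
\begin{equation}\label{kin}
\partial_t\rho=u\cdot N_\rho\quad\text{on }M,
\end{equation}
where $u$ is evaluated on $\Gamma_\rho$. Since $\cH(B_\rho)=\int_{\Gamma_\rho}n\cdot e_d\,\d\cH$, the capillary energy is
\[
E(\rho):=\cH(\Gamma_\rho)-\cos\vartheta\,\cH(B_\rho)=\int_ML(\cdot,j\rho)\,\d\mu,\qquad L:=|N|-\cos\vartheta\,N\cdot e_d .
\]
The vectors $\nabla_xz,\nabla_x\omega^1,\dots,\nabla_x\omega^{d-1}$ are linearly independent. Hence $L$ is smooth and $\partial_\xi^2L$ is positive definite. If $\omega^{d-1}$ vanishes on $\partial M$, then $\nabla_x\omega^{d-1}$ is parallel to $e_d$ there. Therefore, with $\nu$ the outer normal of $\partial M$,
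\begin{equation}\label{natural}
\text{Young's law \eqref{young}}\quad\Longleftrightarrow\quad\partial_\xi L(\cdot,j\rho)\cdot\nu=0\text{ on }\partial M .
\end{equation}
We write $\langle E'(\rho),\phi\rangle:=\int_M\partial_\zeta L(\cdot,j\rho)\cdot j\phi\,\d\mu$ for $\phi\in H^1(M)$.

Let $\cW_\rho$ be the space of $u\in W^{1,p}(\Omega_\rho;\R^d)$ with zero trace on $B_\rho$, and let $\cV_\rho$ be its divergence-free subspace. The dissipation potential is
\begin{equation}\label{Psi}
\Psi_\rho(v):=\inf\Big\{\int_{\Omega_\rho}W(\D u)\,\d x: u\in\cV_\rho,\ u\cdot N_\rho=v\Big\}.
\end{equation}
With $\Psi^*_\rho$ its Legendre transform, \eqref{free} is formally equivalent to
\begin{equation}\label{edb}
\Psi_\rho(\partial_t\rho)+\Psi_\rho^*(-E'(\rho))=-\frac{\d}{\d t}E(\rho).
\end{equation}

\subsection{Heuristics: a monotonicity formula for the dissipation}\label{sec:heur}
The quantity that controls the regularity of the free surface is
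\begin{equation}\label{I}
I(\rho):=1+\Psi_\rho^*(-E'(\rho)).
\end{equation}
For \eqref{tfe}, an analogous quantity is estimated in \cite{GLN} by testing the equation with its principal part. For \eqref{free}, differentiating $I$ in time would require integrability of $\nabla u$ beyond $L^p$ up to the contact line. We avoid this as follows.

Write $I(t)=I(\rho(t))$ and pretend that $E$ is convex. For $s<t$, equation \eqref{edb}, convexity, and the Fenchel--Young inequality give
\[
\int_s^t\big(\Psi_{\rho(t')}(\partial_t\rho)+I(t')-1\big)\d t'\le\int_s^t\langle-E'(\rho(s)),\partial_t\rho\rangle\,\d t'\le\int_s^t\big(\Psi_{\rho(s)}(\partial_t\rho)+I(s)-1\big)\d t'.
\]
Suppose that $\Psi_{\rho(t')}$ is H\"older continuous in $t'$ with some exponent $\theta>0$. The average $\bar I(s):=\frac1{t-s}\int_s^tI\,\d t'$ then satisfies $\bar I(s)\le I(s)+C(t-s)^\theta\bar I(s)$. Consequently,
\[
\frac{\d}{\d s}\bar I(s)=\frac{\bar I(s)-I(s)}{t-s}\le C(t-s)^{\theta-1}\bar I(s).
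\]
The singularity is integrable, so $I(t)\lesssim\bar I(0)\lesssim I(0)$. This propagates a bound on $I$. It also bounds $I(t)$ by the energy lost up to time $t$, which is what we need for global existence.

\subsection{Heuristics on the contact-line singularity: the restriction $\alpha>d-1$}
At distance $\ell$ from a moving contact line one expects $|\D u|\sim\ell^{-1}$. This is $p$-integrable exactly if $p<2$, that is, $\alpha>1$. In the same range, functions in the trace space $W^{1-1/p,p}(M)$ have no boundary values on $\partial M$. The no-slip condition then puts no constraint on the normal velocity of the free surface.

By duality, a bound on $I$ controls the curvature in $W^{-1/q,q}(M)$ and hence the normal in $W^{1/p,q}(M)$. The latter space embeds into a H\"older space exactly if $\alpha=q/p>d-1$. In this range the dissipation controls the geometry well enough to give the H\"older continuity assumed in \S\ref{sec:heur}.

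\section{Main results and discussion}

\subsection{Main results}
We use the following notion of solution.

\begin{definition}\label{def:sol}
A \emph{solution} of \eqref{free} on $[0,T]$ in a given chart is a family of profiles $\rho\in C([0,T];C^1(M))\cap W^{1,1}(0,T;L^1(M))$ with the following properties. Young's law \eqref{young} holds for every $t$. For almost every $t$ there are $u(t)\in\cV_{\rho(t)}$ and $P(t)\in L^q(\Omega_{\rho(t)})$ such that \eqref{kin} holds almost everywhere on $M$ and
\begin{equation}\label{weak}
\int_{\Omega_{\rho(t)}}\big(W'(\D u):\D\varphi-P\dv\varphi\big)\,\d x+\int_{\Gamma_{\rho(t)}}\dv_\Gamma\varphi\,\d\cH=0\quad\text{for all }\varphi\in C^\infty_{\mathrm c}(\R^d_+;\R^d).
\end{equation}
Moreover, $\|u(t)\|_{W^{1,p}}$ is bounded by an integrable function of $t$. A \emph{global solution} is a family of droplets that is a solution, in suitable charts, on each interval of a locally finite partition of $[0,\infty)$.
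\end{definition}

Identity \eqref{weak} is the usual weak form of the momentum balance together with the stress condition in \eqref{surface}. The spaces for normal velocities and for profiles are
\[
X:=W^{1-1/p,p}(M),\qquad X_0:=\Big\{v\in X:\int_Mv\,\d\mu=0\Big\},\qquad Y:=W^{2-1/q,q}(M).
\]
For $\alpha>d-1$ we have $C^2(M)\subset Y\subset C^{1,1-d/q}(M)$. The first result needs no smallness, and it applies in particular to every $C^2$ droplet that satisfies Young's law.

\begin{theorem}[Existence and a-priori bounds]\label{th:ex}
Suppose $\alpha>d-1$ and $\vartheta\in(0,\pi)$, assume \eqref{W}, and fix a chart. For every $K<\infty$ there are $T>0$ and $C<\infty$ with the following property. If $\rho_0\in Y$ satisfies Young's law, $\|\rho_0\|_Y\le K$, and $K^{-1}\le\rho_0\le1-K^{-1}$, then \eqref{free} has a solution on $[0,T]$ with $\rho(0)=\rho_0$ and
\begin{equation}\label{apriori}
\sup_{0\le t\le T}\|\rho(t)\|_Y+\esssup_{0\le t\le T}\big(\|\partial_t\rho(t)\|_X+\|u(t)\|_{W^{1,p}}+\|P(t)\|_{L^q}\big)\le C .
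\end{equation}
The volume is conserved, and for all $s,t\in[0,T]$ we have
\begin{gather}
E(\rho(t))+\int_0^t\int_{\Omega_{\rho(t')}}W'(\D u):\D u\,\d x\,\d t'=E(\rho_0),\label{energy}\\
\|\rho(t)-\rho(s)\|_{L^\infty(M)}\le C|t-s|^\kappa,\qquad\kappa:=\frac{2\alpha+2-d}{\alpha+1+d(\alpha-1)} .\label{holder}
\end{gather}
\end{theorem}

Thus the contact line is H\"older continuous in time, with exponent $\frac{2\alpha}{3\alpha-1}$ for $d=2$ and $\frac12$ for $d=3$. Next, consider a spherical cap
\[
\Omega_*:=\{x\in\R^d_+:|x+R\cos\vartheta\,e_d|<R\},\qquad R>0,
\]
and fix a chart in which $\Omega_*=\Omega_{\rho_*}$.

\begin{theorem}[Global existence and asymptotic stability]\label{th:stab}
Suppose $\alpha>d-1$ and $\vartheta\in(0,\pi)$, and assume \eqref{W}. For every $K<\infty$ there are $\eps>0$ and $C<\infty$ with the following property. If a profile $\rho_0\in Y$ satisfies Young's law and
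\[
|\Omega_{\rho_0}|=|\Omega_*|,\qquad\|\rho_0\|_Y\le K,\qquad\|\rho_0-\rho_*\|_{L^1}\le\eps,
\]
then \eqref{free} has a global solution starting from $\Omega_{\rho_0}$. It has the form $\Omega(t)=a(t)+\Omega_{\tilde\rho(t)}$ with horizontal vectors $a(t)$, where
\begin{equation}\label{decay}
\|\tilde\rho(t)\|_Y\le C,\qquad\|\tilde\rho(t)-\rho_*\|_{H^1}\le C(1+t)^{-\frac1{\alpha-1}}\qquad\text{for all }t\ge0 .
\end{equation}
In particular, $\tilde\rho(t)\to\rho_*$ in $C^1(M)$. For the power law, there is also a vector $a_\infty$ with $|a(t)-a_\infty|\le C(1+t)^{-\frac1{\alpha-1}}$.
\end{theorem}

\begin{theorem}[Motion of the contact line]\label{th:move}
Let $\vartheta\in(0,\pi)$ and assume \eqref{W}.
\begin{enumerate}[(i)]
\item If $\alpha>d-1$, there are global solutions with smooth initial droplets whose wetted area converges to a value larger than the initial one. There are others for which it converges to a smaller value.
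\item If $\alpha\le1$, the contact line of every solution is at rest.
\end{enumerate}
\end{theorem}

\subsection{Discussion}
In two dimensions, Theorem~\ref{th:move} decides the no-slip paradox for the whole class \eqref{W}: contact points can move if and only if the liquid is shear-thinning at high shear rates. Part (ii) is the classical obstruction of \cite{HS,DD,PS}, and we prove it only to have both statements for the same notion of solution.

To our knowledge, these are the first solutions of a free-surface Stokes problem in which a contact line with angle in $(0,\pi)$ moves over a wall without slip. The closest earlier result is \cite{GLN}. It motivated this work, and the strategy of propagating the dissipation through a variational time discretization is also used there. Compared with \cite{GLN}, we make no lubrication approximation, reach all $\alpha>1$ in the planar case, allow large data for local existence, and treat three-dimensional droplets and more general rheologies. On the other hand, \cite{GLN} bounds the contact-line velocity in $L^2$, whereas we obtain only \eqref{holder}. The exponent in \eqref{decay} agrees with the one found for positive power-law films in \cite{JLN}.

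The existence theory for Newtonian liquids with moving contact lines relies on slip, apart from limiting values of the angle; see \cite{Sol,Schw}. Planar flows near equilibrium with a dynamic contact angle are treated in \cite{ZT,GT,TW,Yang}, and for the stability of capillary surfaces in three dimensions we refer to \cite{GTY}. For a small fixed angle and Navier slip, local well-posedness near a planar wedge is proved in \cite{GKLMS}. For non-Newtonian two-phase flows with surface tension, varifold solutions were constructed in \cite{Plot,Abels}. These papers do not address contact-line motion.

Several of our tools are standard: minimizing movements and the formulation \eqref{edb} (see \cite{AGS}, and \cite{MRS} for state-dependent dissipation), convex splitting \cite{ES}, the Piola transform, and the \L ojasiewicz--Simon argument \cite{Simon}. For a convex energy and a fixed norm, it is classical that the slope decreases along the flow \cite{AGS}. The averaged version in \S\ref{sec:heur} tolerates a merely H\"older continuous dissipation potential. We do not know of an earlier use of it.

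\subsection{Outlook}
We do not prove uniqueness, nor that the contact line has a velocity. Both seem to require higher integrability of $\nabla u$ near the contact line. The range $1<\alpha\le2$ in three dimensions also remains open, since there the dissipation does not control the normal uniformly. Finally, it would be interesting to derive \eqref{tfe} from our solutions in the limit $\vartheta\downarrow0$.

\subsection{Conventions}
We write $A\lesssim B$ if $A\le CB$ with a constant that depends only on $d$, $W$, $\vartheta$, the chart, and the exponent $r$ and reference profile $\rho_\circ$ fixed below. A subscript indicates further dependence. Function spaces without a stated domain are taken over $M$, and $(\cdot,\cdot)$ is the pairing given by $\mu$. For embeddings, traces, duality, and real interpolation of Sobolev spaces we refer to \cite{Gris,Trie}.

Except in the proof of Theorem~\ref{th:move}(ii), we assume $\alpha>d-1$, so that $1<p<2\le d<q$. We fix $r\in(d,q)$ and put
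\[
\sigma:=\tfrac1p=1-\tfrac1q,\qquad Z:=W^{2-1/r,r}(M).
\]
Then $X=W^{1-\sigma,p}$ and $Y=W^{1+\sigma,q}$. The embeddings $Y\subset Z\subset C^1$ are compact, and $H^1$ is dense in $X$. There is $\theta\in(0,1)$ such that
\begin{equation}\label{interp}
\|f\|_Z\lesssim\|f\|_{L^1}^\theta\|f\|_Y^{1-\theta}.
\end{equation}
Indeed, $Y$ has more smoothness and more integrability than $Z$. Extension and mollification at scale $\ell\le1$ therefore give $\|f\|_Z\lesssim\ell^{\theta_1}\|f\|_Y+\ell^{-\theta_2}\|f\|_{L^1}$ with $\theta_1,\theta_2>0$, and one optimizes in $\ell$.

\subsection{Outline}
In \S\ref{sec:diss} we show that $\Psi_\rho$ is comparable to $\|\cdot\|_X^p$ and is Lipschitz in $\rho\in Z$. In \S\ref{sec:energy} we show that a bound on $I$ gives Young's law and a bound in $Y$, and we study $E$ near a cap. In \S\ref{sec:time} we prove the monotonicity formula for a time discretization, pass to the limit, and deduce the three theorems.

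\section{Estimates for the dissipation potential}\label{sec:diss}

We begin on the fixed domain $\hat\Omega$, which corresponds to $\rho\equiv1$. We denote the associated objects by $\hat B$, $\hat N$, $\hat\cW$, and $\hat\cV$.

\begin{lemma}\label{lem:trace}
The map $U\mapsto(\dv U,U\cdot\hat N)$ from $\hat\cW$ to
\[
\Big\{(f,v)\in L^p(\hat\Omega)\times X:\int_{\hat\Omega}f\,\d x=\int_Mv\,\d\mu\Big\}
\]
is bounded and has a bounded linear right inverse.
\end{lemma}

\begin{proof}
Boundedness follows from the trace theorem. Extension by zero across a Lipschitz boundary is bounded on $W^{s,p}$ if $sp<1$ \cite[\S1.4.4]{Gris}. This applies to $s=1-1/p$ because $p<2$. Hence the field equal to $v\hat N/|\hat N|^2$ on $M$ and to $0$ on $\hat B$ belongs to $W^{1-1/p,p}(\partial\hat\Omega)$. Let $U_1\in\hat\cW$ be a bounded linear extension of it. Then $f-\dv U_1$ has mean zero. Bogovski\u\i's operator \cite[\S III.3]{Galdi} gives $U_2\in W^{1,p}_0(\hat\Omega;\R^d)$ with $\dv U_2=f-\dv U_1$, and we take $U=U_1+U_2$.
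\end{proof}

From now on we fix a reference profile $\rho_\circ\in Y$. By $\cN$ we denote a small closed ball in $Z$ centered at $\rho_\circ$, which we shrink finitely many times. By $\frac12\cN$ we denote the concentric ball of half the radius.

\begin{lemma}\label{lem:diffeo}
For $\rho\in\cN$ there are $C^1$ diffeomorphisms $\Phi_\rho$ from the closure of $\hat\Omega$ onto the closure of $\Omega_\rho$ that map $\hat B$ onto $B_\rho$ and $\omega\in M$ to $\Lambda(\omega,\rho(\omega))$. They satisfy $\det\nabla\Phi_\rho\gtrsim1$, and $\rho\mapsto\Phi_\rho$ is Lipschitz from $\cN$ to $W^{2,r}(\hat\Omega;\R^d)$.
\end{lemma}

\begin{proof}
Fix $0<c<\min\rho_\circ$ and smooth functions $f_0,\chi$ on $[0,1]$ with $f_0'>0$, $\chi'\ge0$, $f_0(1)=c$, and $\chi(1)=1$, such that $f_0(z)=z$ and $\chi(z)=0$ near $z=0$. Let $\mathsf E\colon Z\to W^{2,r}(M\times(0,1))$ be a bounded right inverse of the trace at $z=1$ whose values vanish near $z=0$. For a smooth function $\bar\rho>c$ put
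\[
f_\rho(\omega,z):=f_0(z)+\chi(z)(\bar\rho(\omega)-c)+\mathsf E(\rho-\bar\rho)(\omega,z).
\]
Since $W^{2,r}\subset C^1$, we have $\partial_zf_\rho\ge\frac12\min f_0'$ if $\bar\rho$ is close to $\rho_\circ$ in $Z$ and $\cN$ is small. Define $\Phi_\rho(\Lambda(\omega,z)):=\Lambda(\omega,f_\rho(\omega,z))$, and let $\Phi_\rho$ be the identity outside the collar. The Lipschitz bound holds because $\Lambda$ is smooth and $W^{1,r}$ is an algebra.
\end{proof}

\begin{proposition}\label{prop:Psi}
The following holds for $\rho,\tilde\rho\in\cN$, $v\in X_0$, and $F\in X_0^*$.
\begin{enumerate}[(i)]
\item Lemma~\ref{lem:trace} holds on $\Omega_\rho$, with constants independent of $\rho$.
\item The infimum in \eqref{Psi} is attained, and minimizers satisfy $\|u\|^p_{W^{1,p}}\lesssim1+\|v\|_X^p$. The functional $\Psi_\rho$ is convex and continuous on $X_0$, and
\begin{equation}\label{growth}
0\le\Psi_\rho(v)\lesssim\|v\|_X^p\lesssim1+\Psi_\rho(v),\qquad\|F\|_{X_0^*}^q\lesssim\Psi^*_\rho(F)\lesssim1+\|F\|_{X_0^*}^q .
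\end{equation}
For the power law we also have $\|v\|_X^p\lesssim\Psi_\rho(v)$.
\item We have
\begin{equation}\label{lip}
|\Psi_\rho(v)-\Psi_{\tilde\rho}(v)|\lesssim\|\rho-\tilde\rho\|_Z\big(1+\|v\|_X^p\big).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Define the Piola transform $U$ of $u$ by
\[
u\circ\Phi_\rho=\mathsf A_\rho U,\qquad\mathsf A_\rho:=(\det\nabla\Phi_\rho)^{-1}\nabla\Phi_\rho .
\]
By Lemma~\ref{lem:diffeo}, the matrices $\mathsf A_\rho^{\pm1}$ and $(\nabla\Phi_\rho)^{-1}$ are Lipschitz functions of $\rho\in\cN$ with values in $W^{1,r}(\hat\Omega)$. Since $r>d$, we have $W^{1,r}(\hat\Omega)\subset L^\infty$ and $W^{1,p}(\hat\Omega)\subset L^{rp/(r-p)}$. Thus multiplication by $W^{1,r}$ functions is bounded on $W^{1,p}(\hat\Omega)$, and $u\mapsto U$ is an isomorphism $\cW_\rho\to\hat\cW$ with uniform bounds. By change of variables,
\[
\dv U=\det\nabla\Phi_\rho\,(\dv u)\circ\Phi_\rho,\qquad U\cdot\hat N=u\cdot N_\rho .
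\]
This proves (i).

Next, let $\mathsf D_\rho U:=(\D u)\circ\Phi_\rho$, which is the symmetric part of $\nabla(\mathsf A_\rho U)(\nabla\Phi_\rho)^{-1}$. Then
\begin{equation}\label{Dlip}
\|\mathsf D_\rho U-\mathsf D_{\tilde\rho}U\|_{L^p}\lesssim\|\rho-\tilde\rho\|_Z\|U\|_{W^{1,p}} .
\end{equation}
Korn's inequality on the Lipschitz domain $\Omega_{\rho_\circ}$, for fields vanishing on $B_{\rho_\circ}$, gives $\|U\|_{W^{1,p}}\lesssim\|\mathsf D_{\rho_\circ}U\|_{L^p}$ on $\hat\cW$. By \eqref{Dlip} the same holds for all $\rho\in\cN$, after shrinking $\cN$. Now
\[
\Psi_\rho(v)=\inf\Big\{\int_{\hat\Omega}W(\mathsf D_\rho U)\det\nabla\Phi_\rho\,\d x:U\in\hat\cV,\ U\cdot\hat N=v\Big\},
\]
and the admissible class does not depend on $\rho$. The direct method, \eqref{W}, and Lemma~\ref{lem:trace} give the claims on $\Psi_\rho$ in (ii). The bounds on $\Psi_\rho^*$ follow by taking Legendre transforms.

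Finally, convexity and \eqref{W} imply $|W'(A)|\lesssim|A|^{p-1}$. Insert a minimizer for $\rho$ into the functional for $\tilde\rho$, use \eqref{Dlip} and H\"older's inequality, and then exchange $\rho$ and $\tilde\rho$. This gives \eqref{lip}.
\end{proof}

\section{Estimates for the capillary energy}\label{sec:energy}

\subsection{Linear estimates}
Let $Q$ be a continuous field of positive definite symmetric forms on $\R\oplus TM$. For $g=(g_0,g_1)\in L^2$, let $f=\cS_Qg\in H^1$ be the solution of
\[
\int_MQ\,jf\cdot j\phi\,\d\mu=\int_Mg\cdot j\phi\,\d\mu\quad\text{for all }\phi\in H^1 .
\]
For smooth $Q$, the $L^q$ theory of the conormal problem \cite{ADN,Amann} states that $\cS_Q$ is bounded from $L^q\times L^q$ to $W^{1,q}$ and from $L^q\times W^{1,q}$ to $W^{2,q}$. By real interpolation,
\begin{equation}\label{smoothQ}
\cS_Q\colon L^q\times W^{\sigma,q}\to Y\quad\text{is bounded for smooth }Q .
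\end{equation}
Recall that $W^{\sigma,q}\subset C^0$, because $\sigma q=\alpha>d-1$.

\begin{lemma}\label{lem:dual}
\begin{enumerate}[(i)]
\item For every $F\in X^*$ there is $g$ with $\|g\|_{W^{\sigma,q}}\lesssim\|F\|_{X^*}$ such that $\langle F,\phi\rangle=\int_Mg\cdot j\phi\,\d\mu$ for all $\phi\in H^1$.
\item For $g\in W^{\sigma,q}$, the functional $\phi\mapsto\int_Mg\cdot j\phi\,\d\mu$ extends boundedly to $X$ if and only if $g_1\cdot\nu=0$ on $\partial M$. In this case its norm is $\lesssim\|g\|_{W^{\sigma,q}}$.
\end{enumerate}
In particular, a profile $\rho\in Y$ satisfies Young's law if and only if $E'(\rho)\in X^*$, and then $\|E'(\rho)\|_{X^*}$ is bounded in terms of $\|\rho\|_Y$.
\end{lemma}

\begin{proof}
(i) Let $f$ solve $\int_Mjf\cdot j\phi\,\d\mu=\langle F,\phi\rangle$ for all smooth $\phi$. The map $F\mapsto f$ is bounded from $(W^{1,p})^*$ to $W^{1,q}$ and from $(L^p)^*$ to $W^{2,q}$. By interpolation it is bounded from $X^*$ to $Y$. Take $g=jf$.

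(ii) Suppose $g_1\cdot\nu=0$. The term with $g_0$ is harmless. By a partition of unity and a change of coordinates, it suffices to bound $\int_{y_{d-1}>0}g_1\cdot\nabla\phi\,\d y$, where the last component of $g_1$ vanishes on $\{y_{d-1}=0\}$. Reflect this component oddly, and reflect $\phi$ and the other components evenly. These reflections are bounded in the respective spaces. For the odd one, this uses the zero trace and $1/q<\sigma<1$. On $\R^{d-1}$ the gradient maps $W^{1-\sigma,p}$ into the dual of $W^{\sigma,q}$, which gives the bound.

Conversely, let $\phi$ be smooth and put $\phi_\eps:=\phi\,(1-\operatorname{dist}(\cdot,\partial M)/\eps)_+$. Then
\[
\|\phi_\eps\|_X\lesssim\|\phi_\eps\|_{L^p}^\sigma\|\phi_\eps\|_{W^{1,p}}^{1-\sigma}\lesssim_\phi\eps^{\frac1p-\frac1q}\to0,\qquad\int_Mg\cdot j\phi_\eps\,\d\mu\to\int_{\partial M}(g_1\cdot\nu)\,\phi .
\]
So boundedness on $X$ forces $g_1\cdot\nu=0$. The last claim follows from (ii) with $g=\partial_\zeta L(\cdot,j\rho)$ and from \eqref{natural}.
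\end{proof}

\begin{lemma}\label{lem:rough}
If $Q\in W^{\sigma,q}$ is positive definite, then $\cS_Q\colon W^{\sigma,q}\to Y$ is bounded.
\end{lemma}

\begin{proof}
Choose smooth $Q_k\to Q$ in $W^{\sigma,q}$ and let $f_k:=\cS_{Q_k}g$. Then $f_k\in Y$ by \eqref{smoothQ}, and $f_k\to\cS_Qg$ in $H^1$. It suffices to bound $f_k$ in $Y$ uniformly for large $k$.

From the Gagliardo seminorm one reads off the product estimate
\begin{equation}\label{product}
\|hh'\|_{W^{\sigma,q}}\le C_0\sup_{\operatorname{supp}h'}|h|\;\|h'\|_{W^{\sigma,q}}+C_0\|h\|_{W^{\sigma,q}}\|h'\|_{L^\infty}.
\end{equation}
For each point of $M$, choose a smooth positive definite field that agrees with $Q$ at this point. Choose also a neighborhood of the point on which the two fields differ by little, compared with the reciprocal of the operator norm in \eqref{smoothQ}. By compactness we get a finite partition of unity $(\chi_i)$ and smooth fields $Q^i$ such that, for large $k$,
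\begin{equation}\label{frozen}
\big\|\cS_{Q^i}\big((Q^i-Q_k)j(\chi_if_k)\big)\big\|_Y\le\tfrac12\|\chi_if_k\|_Y+C\|f_k\|_{C^1}.
\end{equation}
Here we used \eqref{product}, and $C$ is independent of $k$ and $g$.

Put $\mathsf C_i(z,\xi):=(0,z\nabla\chi_i)$, so that $j(\chi_if)=\chi_ijf+\mathsf C_ijf$. Testing the equation for $f_k$ with $\chi_i\phi$ gives
\[
\chi_if_k=\cS_{Q^i}\big((Q^i-Q_k)j(\chi_if_k)+h_i\big),\quad h_i:=(\chi_i+\mathsf C_i^\top)g+Q_k\mathsf C_ijf_k-\mathsf C_i^\top Q_kjf_k .
\]
The last term of $h_i$ has only a scalar component, and $\mathsf C_ijf_k$ contains no derivative of $f_k$. Hence the norm of $h_i$ in $L^q\times W^{\sigma,q}$ is at most $C(\|g\|_{W^{\sigma,q}}+\|f_k\|_{C^1})$. Using \eqref{smoothQ} and \eqref{frozen} and summing over $i$, we obtain $\|f_k\|_Y\le C(\|g\|_{W^{\sigma,q}}+\|f_k\|_{C^1})$. Ehrling's lemma and $\|f_k\|_{H^1}\le C\|g\|_{L^2}$ finish the proof.
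\end{proof}

\subsection{Nonlinear estimates}
We now replace $E$ by a globally convex functional whose derivative controls the $Y$ norm.

\begin{proposition}\label{prop:E}
After shrinking $\cN$, there are $\lambda>0$ and a uniformly convex $C^1$ functional $\cE$ on $H^1$ with the following properties.
\begin{enumerate}[(i)]
\item For $\rho\in\cN$ we have $\cE(\rho)=E(\rho)+\frac\lambda2\|\rho\|_{L^2}^2$ and $\cE'(\rho)=E'(\rho)+\lambda\rho$.
\item If $\rho\in H^1$ has mean value in $(0,1)$ and $\cE'(\rho)$ is bounded on $H^1\cap X_0$ in the norm of $X$, then $\rho\in Y$ and
\begin{equation}\label{reg}
\|\rho\|_Y\lesssim1+\|\cE'(\rho)\|_{X_0^*}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1. Construction.}
Let $\zeta_\circ:=j\rho_\circ\in W^{\sigma,q}$. Since $\partial_\xi^2L$ is positive definite, we can choose $\lambda$ so large that
\[
Q:=\partial_\zeta^2L(\cdot,\zeta_\circ)+\lambda\,e_z\otimes e_z\in W^{\sigma,q},\qquad e_z:=(1,0),
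\]
is positive definite. Write $L(\omega,\zeta+\eta)=\mathsf T(\omega,\zeta,\eta)+\mathsf R(\omega,\zeta,\eta)$, where $\mathsf T$ is the Taylor polynomial of degree two in $\eta$. Let $\chi$ be a smooth cut-off with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and put $\mathsf R_\delta:=\chi(|\eta|/\delta)\mathsf R$ for small $\delta>0$. As $\mathsf R$ vanishes to third order at $\eta=0$,
\begin{equation}\label{Rsmall}
|\partial_\eta^2\mathsf R_\delta|\lesssim\delta
\end{equation}
for all $\eta$ and all $(\omega,\zeta)$ in a compact neighborhood of the graph of $\zeta_\circ$. For $\rho=\rho_\circ+f$ define
\[
\cE(\rho):=\int_M\Big((\mathsf T+\mathsf R_\delta)(\cdot,\zeta_\circ,jf)+\tfrac\lambda2\rho^2\Big)\d\mu .
\]
The Hessian of the integrand is $Q+O(\delta)$. So $\cE$ is $C^1$ and uniformly convex if $\delta$ is small. Once $\delta$ is fixed in Step~3, we shrink $\cN$ so that $|jf|<\delta$ on it. This gives (i).

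\medskip\noindent\textbf{Step 2. Removing the constraint on the mean.}
Let $\rho$ be as in (ii), with mean value $\bar\rho$. Uniform convexity gives
\[
\|\rho-\bar\rho\|_{H^1}^2\lesssim\langle\cE'(\rho)-\cE'(\bar\rho),\rho-\bar\rho\rangle\lesssim\big(1+\|\cE'(\rho)\|_{X_0^*}\big)\|\rho-\bar\rho\|_{H^1}.
\]
Since $|\langle\cE'(\rho),1\rangle|\lesssim1+\|\rho\|_{H^1}$, it follows that $\|\cE'(\rho)\|_{X^*}\lesssim1+\|\cE'(\rho)\|_{X_0^*}$.

\medskip\noindent\textbf{Step 3. Regularity.}
Represent $\cE'(\rho)$ by $g\in W^{\sigma,q}$ as in Lemma~\ref{lem:dual}(i). Then $f=\rho-\rho_\circ$ is a fixed point of the map
\[
\mathcal Tf':=\cS_Q\big(g-g_\circ-\partial_\eta\mathsf R_\delta(\cdot,\zeta_\circ,jf')\big),\qquad g_\circ:=\partial_\zeta L(\cdot,\zeta_\circ)+\lambda\rho_\circ e_z\in W^{\sigma,q}.
\]
By \eqref{Rsmall}, $\mathcal T$ is a contraction on $H^1$ for small $\delta$. In local trivializations, $\partial_\eta\mathsf R_\delta$ is bounded, Lipschitz in $(\omega,\zeta)$, and Lipschitz in $\eta$ with constant $\lesssim\delta$. Since $\sigma<1$, this implies
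\[
\|\partial_\eta\mathsf R_\delta(\cdot,\zeta_\circ,jf')\|_{W^{\sigma,q}}\le C\delta\|f'\|_Y+C_\delta .
\]
By Lemma~\ref{lem:rough} we can fix $\delta$, independently of $g$, so that
\[
\|\mathcal Tf'\|_Y\le\tfrac12\|f'\|_Y+C\big(1+\|g\|_{W^{\sigma,q}}\big).
\]
Thus $\mathcal T$ preserves the ball in $Y$ of radius $2C(1+\|g\|_{W^{\sigma,q}})$. This ball is closed in $H^1$, so it contains the unique fixed point $f$. This proves \eqref{reg}.
\end{proof}

The next lemma identifies $E'$ with the surface tension force in \eqref{weak}.

\begin{lemma}\label{lem:firstvar}
If a profile $\rho\in Y$ satisfies Young's law and $\varphi\in C_{\mathrm c}^\infty(\R^d_+;\R^d)$, then
\[
\langle E'(\rho),\varphi\cdot N_\rho\rangle=\int_{\Gamma_\rho}\dv_\Gamma\varphi\,\d\cH .
\]
\end{lemma}

\begin{proof}
For any smooth profile this is the first variation of area, because the flow of $\varphi$ fixes the substrate and moves the profile with initial speed $\varphi\cdot N_\rho$. In general, take smooth profiles $\rho_k\to\rho$ in $Y$. The right-hand sides converge. The functions $\phi_k:=\varphi\cdot N_{\rho_k}$ are bounded in $W^{\sigma,q}$ and converge uniformly, hence they converge in $X$. They are all supported where some fixed $\chi\in C^\infty_{\mathrm c}(M\setminus\partial M)$ equals one. By Lemma~\ref{lem:dual}(ii), the functionals $\phi\mapsto\langle E'(\rho_k),\chi\phi\rangle$ are bounded in $X^*$. They converge on smooth functions, and hence weak-$*$. So the left-hand sides converge as well.
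\end{proof}

\subsection{The energy near a spherical cap}
We use the quantitative isoperimetric inequality of Pascale and Pozzetta \cite[Theorem~1.1]{PP}. It states that for every droplet $\Omega$ with $|\Omega|=|\Omega_*|$ there is a horizontal vector $a$ such that
\begin{equation}\label{PP}
|\Omega\triangle(\Omega_*+a)|^2\le C\big(E(\Omega)-E(\Omega_*)\big),
\end{equation}
where $C$ depends only on $d$, $\vartheta$, and $|\Omega_*|$. We also use the elementary bound
\begin{equation}\label{shift}
\min\{|a|,1\}\lesssim|\Omega_*\triangle(\Omega_*+a)| .
\end{equation}

\begin{lemma}\label{lem:cap}
Let $\rho_\circ=\rho_*$ and let $\cN$ be small. Suppose that $\rho\in\cN\cap Y$ satisfies Young's law and $|\Omega_\rho|=|\Omega_*|$, and put $e:=E(\rho)-E(\rho_*)\ge0$. Then
\begin{equation}\label{loja}
e^{1/2}\lesssim\|E'(\rho)\|_{X_0^*}.
\end{equation}
Moreover, $\Omega_\rho=a+\Omega_{\tilde\rho}$ for a horizontal vector $a$ and a profile $\tilde\rho$ with
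\begin{equation}\label{recenter}
\|\tilde\rho\|_Y\lesssim1+\|\rho\|_Y,\qquad\|\tilde\rho-\rho_*\|_{H^1}^2\lesssim e .
\end{equation}
\end{lemma}

\begin{proof}
Take $a$ from \eqref{PP}. By \eqref{shift}, $|a|$ is small if $\cN$ is. Near $\Gamma_{\rho_*}$, translation by $-a$ is a smooth map of the coordinates $(\omega,z)$ that is close to the identity and preserves $\partial M\times(0,1)$. It therefore maps $\Gamma_\rho$ to the graph of a profile $\tilde\rho$, and it induces a diffeomorphism $\psi$ of $M$ that is $C^1$-close to the identity. Furthermore, $j\tilde\rho\circ\psi$ is a smooth function of $(\omega,j\rho,a)$. Smooth superpositions and bi-Lipschitz changes of variables preserve $W^{\sigma,q}$, which proves the first bound in \eqref{recenter}. In the same way $\Omega_*+a=\Omega_{\rho_a}$. Both $\tilde\rho$ and $\rho_a$ are $C^1$-close to $\rho_*$.

Let $(\rho^1,\rho^0)$ be either $(\tilde\rho,\rho_*)$ or $(\rho,\rho_a)$, and put $f:=\rho^1-\rho^0$. In both cases $f$ has mean zero, $E(\rho^1)-E(\rho^0)=e$, and $\|f\|_{L^1}^2\lesssim e$ by \eqref{PP}. Since $\rho^0$ minimizes $E$ at fixed volume, $\langle E'(\rho^0),f\rangle=0$. With $\mathsf q:=\int_M\partial_\zeta^2L(\cdot,j\rho^0)jf\cdot jf\,\d\mu$, Taylor's formula yields
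\[
\big|e-\tfrac12\mathsf q\big|+\big|\langle E'(\rho^1),f\rangle-\mathsf q\big|\lesssim\|f\|_{C^1}\|f\|_{H^1}^2 .
\]
Positivity of $\partial_\xi^2L$ and Ehrling's lemma give $\|f\|_{H^1}^2\lesssim\mathsf q+C\|f\|_{L^1}^2$. As $\|f\|_{C^1}$ is small, we conclude first that $\|f\|_{H^1}^2\lesssim e$, and then that $\langle E'(\rho^1),f\rangle\ge e$. For the first pair this gives the second bound in \eqref{recenter}. For the second pair it gives $e\lesssim\|E'(\rho)\|_{X_0^*}\,e^{1/2}$, which is \eqref{loja}.
\end{proof}

\section{Construction of solutions by time discretization}\label{sec:time}

Let $\rho_\circ\in Y$ and $\cN$ be as above. We consider initial data with
\begin{equation}\label{data}
\rho_0\in\tfrac12\cN\cap Y,\qquad I(\rho_0)\le K .
\end{equation}
Let $\tau>0$. If $\rho_{k-1}\in\cN$, we write $\Psi_{k-1}:=\Psi_{\rho_{k-1}}$ and let $\rho_k$ be the minimizer of
\begin{equation}\label{scheme}
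\rho\longmapsto\cE(\rho)-\lambda(\rho_{k-1},\rho)+\tau\,\Psi_{k-1}\Big(\frac{\rho-\rho_{k-1}}\tau\Big)\qquad\text{on }\rho_{k-1}+(H^1\cap X_0).
\end{equation}
It exists and is unique, because the functional is continuous and uniformly convex. We put $\rho_{-1}:=\rho_0$ and, for $k\ge0$,
\[
v_k:=\frac{\rho_k-\rho_{k-1}}\tau,\qquad F_k:=\lambda\rho_{k-1}-\cE'(\rho_k),\qquad I_k:=1+\Psi_{k-1}^*(F_k).
\]
In particular, $F_0=-E'(\rho_0)$ and $I_0=I(\rho_0)$.

\begin{lemma}\label{lem:step}
Let $k\ge1$ and $\rho_{k-1}\in\cN$. Then $F_k\in X_0^*$ and
\begin{equation}\label{EL}
\langle F_k,v_k\rangle=\Psi_{k-1}(v_k)+I_k-1 .
\end{equation}
For such $k$, and for $k=0$, we have
\begin{equation}\label{bounds}
\|\rho_k\|_Y^q+\|v_k\|_X^p\lesssim I_k .
\end{equation}
If $k\ge1$ and also $\rho_k\in\cN$, then
\begin{equation}\label{disc-energy}
\tau\big(\Psi_{k-1}(v_k)+I_k-1\big)\le E(\rho_{k-1})-E(\rho_k).
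\end{equation}
\end{lemma}

\begin{proof}
Let $w\in H^1\cap X_0$. Compare $\rho_k$ with $\rho_k+s\tau(w-v_k)$ in \eqref{scheme}, use the convexity of $\Psi_{k-1}$, and let $s\downarrow0$. This gives
\[
\langle F_k,w-v_k\rangle\le\Psi_{k-1}(w)-\Psi_{k-1}(v_k).
\]
By \eqref{growth} and density, $F_k$ extends to an element of $X_0^*$ that is a subgradient of $\Psi_{k-1}$ at $v_k$. This is \eqref{EL}.

By \eqref{growth} and \eqref{EL}, we have $\|F_k\|_{X_0^*}^q\lesssim I_k$ and $\|v_k\|_X^p\lesssim1+\|F_k\|_{X_0^*}\|v_k\|_X$. Together with \eqref{reg} and $0<\rho_{k-1}<1$, this proves \eqref{bounds}. For $k=0$ the same bounds hold, since $v_0=0$. Finally, the convexity of $\cE$ and of $\|\cdot\|_{L^2}^2$ gives
\[
\tau\langle F_k,v_k\rangle\le\tfrac\lambda2\big(\|\rho_k\|_{L^2}^2-\|\rho_{k-1}\|_{L^2}^2\big)+\cE(\rho_{k-1})-\cE(\rho_k).
\]
By Proposition~\ref{prop:E}(i) this is \eqref{disc-energy}.
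\end{proof}

The next proposition is the rigorous form of \S\ref{sec:heur}.

\begin{proposition}[Discrete monotonicity formula]\label{prop:mono}
For every $K$ there is $T>0$ such that, for all data \eqref{data} and all $\tau>0$, the scheme is well defined for $n\tau\le T$. For $1\le n\le T/\tau$ we have $\rho_n\in\cN$ and
\begin{equation}\label{mono}
I_n\le\frac2n\sum_{k=1}^nI_k\le4I_0 .
\end{equation}
\end{proposition}

\begin{proof}
We argue by induction. Suppose that $\rho_k\in\cN$ and $I_k\le4K$ for $0\le k\le n-1$. Then $\rho_n$ is defined. By \eqref{bounds} and \eqref{interp},
\begin{equation}\label{timeholder}
\|\rho_k-\rho_l\|_Z\lesssim_K(|k-l|\tau)^\theta\qquad\text{for }-1\le k,l\le n-1 .
\end{equation}

\medskip\noindent\textbf{Step 1. Comparison with averages.}
For $0\le m\le n-1$ put $\bar I_m:=\frac1{n-m}\sum_{k=m+1}^nI_k$. Since $\cE$ is convex,
\[
\langle\cE'(\rho_m),\rho_n-\rho_m\rangle\le\cE(\rho_n)-\cE(\rho_m)\le\sum_{k=m+1}^n\langle\cE'(\rho_k),\rho_k-\rho_{k-1}\rangle .
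\]
By the definition of $F_k$, this means
\[
\sum_{k=m+1}^n\langle F_k,v_k\rangle\le\sum_{k=m+1}^n\big(\langle F_m,v_k\rangle+\lambda(\rho_{k-1}-\rho_{m-1},v_k)\big).
\]
We use \eqref{EL} on the left and $\langle F_m,v_k\rangle\le\Psi_{m-1}(v_k)+I_m-1$ on the right. With \eqref{lip} we obtain
\begin{align*}
(n-m)(\bar I_m-I_m)&\le\sum_{k=m+1}^n\big(\Psi_{m-1}(v_k)-\Psi_{k-1}(v_k)+\lambda(\rho_{k-1}-\rho_{m-1},v_k)\big)\\
&\lesssim\sum_{k=m+1}^n\|\rho_{k-1}-\rho_{m-1}\|_Z\big(1+\|v_k\|_X^p\big).
\end{align*}
Only profiles with index at most $n-1$ appear in the $Z$ norm. So \eqref{timeholder} and \eqref{bounds} give a constant $C_K$, independent of $n$ and $\tau$, such that
\begin{equation}\label{average}
I_m\ge(1-\eta_{n-m})\bar I_m,\qquad\eta_l:=C_K(l\tau)^\theta .
\end{equation}

\medskip\noindent\textbf{Step 2. Summation.}
Choose $T$ so that $C_KT^\theta/\theta\le\frac12$. For $1\le m\le n-1$, inequality \eqref{average} yields
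\[
\bar I_{m-1}=\frac{(n-m)\bar I_m+I_m}{n-m+1}\ge\Big(1-\frac{\eta_{n-m}}{n-m+1}\Big)\bar I_m .
\]
We have $\bar I_{n-1}=I_n$ and
\[
\sum_{l=1}^{n-1}\frac{\eta_l}{l+1}\le C_K\tau^\theta\sum_{l=1}^{n-1}l^{\theta-1}\le\frac{C_K(n\tau)^\theta}\theta\le\frac12 .
\]
Hence $\bar I_0\ge\frac12I_n$. Moreover, \eqref{average} with $m=0$ gives $I_0\ge\frac12\bar I_0$. This proves \eqref{mono}, and in particular $I_n\le4K$. Now \eqref{timeholder} holds up to the index $n$ with the same constant. Since $\rho_0\in\frac12\cN$, we get $\rho_n\in\cN$ if $T$ was chosen small in terms of $K$. This closes the induction.
\end{proof}

\begin{proposition}[Passage to the limit]\label{prop:limit}
Let $T=T(K)$ be as in Proposition~\ref{prop:mono}. For all data \eqref{data} there is a solution $\rho\colon[0,T]\to\cN$ of \eqref{free} with $\rho(0)=\rho_0$ and constant volume. It satisfies \eqref{energy}, and \eqref{apriori} with $C=C(K)$. The function $E(\rho(\cdot))$ is Lipschitz, \eqref{edb} holds for almost every $t$, and
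\begin{equation}\label{smoothing}
I(\rho(T))\le2+\frac2T\big(E(\rho_0)-E(\rho(T))\big).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. Compactness.}
Let $\tau=T/n$. Denote by $\rho^\tau$ the piecewise affine interpolant of the $\rho_k$, and put $I^\tau:=I_k$ on $((k-1)\tau,k\tau]$. By \eqref{bounds} and \eqref{mono}, $\rho^\tau$ is bounded in $Y$ and Lipschitz in $X$, uniformly in $\tau$. By \eqref{interp} and the Arzel\`a--Ascoli theorem, a subsequence satisfies
\[
\rho^\tau\to\rho\quad\text{in }C([0,T];Z),\qquad\partial_t\rho^\tau\rightharpoonup\partial_t\rho\quad\text{in }L^p(0,T;X_0).
\]
The limit takes values in $\cN$ and has constant mean. It is bounded in $Y$ at every time and Lipschitz in $X$. Since $X$ is reflexive, it is differentiable in $X$ almost everywhere.

\medskip\noindent\textbf{Step 2. Lower semicontinuity.}
For $\phi\in H^1\cap X_0$ we have
\[
I_k\ge1-\langle E'(\rho_k),\phi\rangle-\lambda(\rho_k-\rho_{k-1},\phi)-\Psi_{k-1}(\phi).
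\]
We pass to the limit using the convergence in $Z\subset C^1$ and \eqref{lip}, and then take the supremum over $\phi$. This gives
\[
I(\rho(t))\le\liminf_{\tau\downarrow0}I^\tau(t)\le4K\qquad\text{for every }t\in(0,T].
\]
Thus $E'(\rho(t))$ is bounded in $X_0^*$, and so also in $X^*$. By Lemma~\ref{lem:dual}, Young's law holds for every $t$. Estimate \eqref{smoothing} follows from \eqref{mono} and the sum of \eqref{disc-energy}.

By \eqref{lip}, we may replace $\Psi_{k-1}$ by $\Psi_{\rho(t)}$ in the sum of \eqref{disc-energy}, at the cost of an error that tends to zero. The functional $v\mapsto\int_0^T\Psi_{\rho(t)}(v(t))\,\d t$ is convex and continuous on $L^p(0,T;X_0)$, hence weakly lower semicontinuous. With Fatou's lemma we arrive at
\begin{equation}\label{edi}
\int_0^T\big(\Psi_\rho(\partial_t\rho)+\Psi_\rho^*(-E'(\rho))\big)\d t\le E(\rho_0)-E(\rho(T)).
\end{equation}

\medskip\noindent\textbf{Step 3. Chain rule.}
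For all $s,t\in[0,T]$, convexity gives
\[
\langle\cE'(\rho(t)),\rho(s)-\rho(t)\rangle\le\cE(\rho(s))-\cE(\rho(t)).
\]
Since $\cE'(\rho(t))$ is bounded in $X_0^*$, the function $\cE(\rho(\cdot))$ is Lipschitz. Dividing by $s-t$ and letting $s\to t$ from both sides shows that its derivative is $\langle\cE'(\rho),\partial_t\rho\rangle$ almost everywhere. The same argument applies to $\frac\lambda2\|\rho\|_{L^2}^2$. Hence $\frac\d{\d t}E(\rho)=\langle E'(\rho),\partial_t\rho\rangle$. By the Fenchel--Young inequality, \eqref{edi} now forces
\begin{equation}\label{fenchel}
\Psi_\rho(\partial_t\rho)+\Psi_\rho^*(-E'(\rho))=-\langle E'(\rho),\partial_t\rho\rangle\quad\text{for almost every }t .
\end{equation}
This is \eqref{edb}.

\medskip\noindent\textbf{Step 4. Velocity and pressure.}
Fix a time at which \eqref{fenchel} holds. Then $\partial_t\rho$ minimizes $\Psi_\rho(v)+\langle E'(\rho),v\rangle$ over $v\in X_0$. Let $u\in\cV_\rho$ be a minimizer in \eqref{Psi} for $v=\partial_t\rho$. It satisfies \eqref{kin} and $\|u\|_{W^{1,p}}\lesssim_K1$, and it minimizes
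\[
\varphi\longmapsto\int_{\Omega_\rho}W(\D\varphi)\,\d x+\langle E'(\rho),\varphi\cdot N_\rho\rangle\qquad\text{on }\cV_\rho .
\]
Therefore the linear functional
\[
\mathsf L(\varphi):=\int_{\Omega_\rho}W'(\D u):\D\varphi\,\d x+\langle E'(\rho),\varphi\cdot N_\rho\rangle,
\]
whose norm on $\cW_\rho$ is $\lesssim_K1$, vanishes on $\cV_\rho$. By Proposition~\ref{prop:Psi}(i), applied with constant $v$, the operator $\dv\colon\cW_\rho\to L^p(\Omega_\rho)$ has a uniformly bounded right inverse. So there is $P$ with $\|P\|_{L^q}\lesssim_K1$ and $\mathsf L(\varphi)=\int_{\Omega_\rho}P\dv\varphi\,\d x$ on $\cW_\rho$. By Lemma~\ref{lem:firstvar} this gives \eqref{weak}. Finally, $\mathsf L(u)=0$ and the chain rule give \eqref{energy}.
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorem~\ref{th:ex}]
The set of $\rho\in Y$ with $\|\rho\|_Y\le K$ and $K^{-1}\le\rho\le1-K^{-1}$ is compact in $Z$. It is therefore covered by finitely many balls $\frac12\cN$ with centers in $Y$. If $\rho_0$ lies in this set and satisfies Young's law, then $I(\rho_0)$ is bounded in terms of $K$, by Lemma~\ref{lem:dual} and \eqref{growth}. Proposition~\ref{prop:limit} gives all assertions except \eqref{holder}.

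For \eqref{holder}, note that $Y\subset C^{1,1-d/q}$ and $X\subset L^{(d-1)p/(d-p)}$. Comparing a function $f$ with its affine Taylor polynomial on balls of radius $\ell\le1$ gives
\[
\|f\|_{L^\infty}\lesssim\ell^{2-d/q}\|f\|_Y+\ell^{1-d/p}\|f\|_X .
\]
We take $f=\rho(t)-\rho(s)$, use \eqref{apriori}, and optimize in $\ell$. The resulting exponent is $(2-d/q)/(1-d/q+d/p)=\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stab}]
Take $\rho_\circ=\rho_*$, with $\cN$ as in Lemma~\ref{lem:cap}, and write $e(\rho):=E(\rho)-E(\rho_*)$.

\medskip\noindent\textbf{Step 1. Global existence.}
If $\rho\in\cN$ and $I(\rho)\le4$, then $\|\rho\|_Y\lesssim1$ by \eqref{growth} and \eqref{reg}. If moreover $|\Omega_\rho|=|\Omega_*|$, the recentered profile of Lemma~\ref{lem:cap} satisfies $\|\tilde\rho\|_Y\le K_1$, with $K_1$ independent of $K$. We may assume $K\ge K_1$.

For $e_0>0$, let $\mathcal A$ be the set of $\rho\in\frac12\cN$ that satisfy Young's law and
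\[
|\Omega_\rho|=|\Omega_*|,\qquad\|\rho\|_Y\le K,\qquad e(\rho)\le e_0 .
\]
On $\mathcal A$, the functional $I$ is bounded in terms of $K$. So Proposition~\ref{prop:limit} provides a solution from each element of $\mathcal A$, on an interval $[0,T]$ with $T$ independent of $e_0$. If $e_0\le T$, then \eqref{smoothing} and $e(\rho(T))\ge0$ give $I(\rho(T))\le4$. The recentered profile $\tilde\rho$ of $\rho(T)$ then satisfies $\|\tilde\rho\|_Y\le K$. By \eqref{recenter} and \eqref{interp}, it also satisfies $\|\tilde\rho-\rho_*\|_Z\lesssim e_0^{\theta/2}$. Energy, volume, and Young's law are invariant under horizontal translations. Hence $\tilde\rho\in\mathcal A$ if $e_0$ is small.

By \eqref{interp}, the initial datum belongs to $\mathcal A$ if $\eps$ is small. We iterate the construction and undo the translations. This gives a global solution which, on each interval $[kT,(k+1)T]$, is described by profiles $\rho(t)\in\cN$ in a translate of the chart, with $\|\rho(t)\|_Y\lesssim_K1$.

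\medskip\noindent\textbf{Step 2. Decay.}
The function $e(t):=e(\rho(t))$ is Lipschitz and nonincreasing. By \eqref{edb}, \eqref{growth}, and \eqref{loja},
\begin{equation}\label{ode}
-e'(t)\ge\Psi_\rho^*(-E'(\rho))\gtrsim e(t)^{q/2}\quad\text{for almost every }t .
\end{equation}
Since $\frac q2-1=\frac{\alpha-1}2$, we get $e(t)\lesssim(1+t)^{-2/(\alpha-1)}$. Lemma~\ref{lem:cap}, applied at each time, provides $a(t)$ and $\tilde\rho(t)$ satisfying \eqref{decay}. Convergence in $C^1$ follows from \eqref{interp}.

\medskip\noindent\textbf{Step 3. Convergence of the position.}
For the power law we also have $\|\partial_t\rho\|_X^p\lesssim\Psi_\rho(\partial_t\rho)\le-e'$. With \eqref{ode} and Young's inequality, this gives $e^{1/2}\|\partial_t\rho\|_X\lesssim-e'$. Moreover, $\partial_t\rho=0$ once $e$ vanishes. Hence, for $s<t$,
\[
|\Omega(t)\triangle\Omega(s)|\le\int_s^t\|\partial_t\rho\|_{L^1}\,\d t'\lesssim e(s)^{1/2}.
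\]
By \eqref{recenter}, \eqref{shift}, and the smallness of $e_0$, we conclude that $|a(t)-a(s)|\lesssim e(s)^{1/2}$. This proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:move}]
\textbf{Proof of (i).}
For $s$ near $1$, the dilated cap $s\Omega_*$ satisfies Young's law and has a smooth profile $\rho^s$, which tends to $\rho_*$ in $C^2$ as $s\to1$. Fix $\chi\in C_{\mathrm c}^\infty(M\setminus\partial M)$ with $\int_M\chi\,\d\mu=1$, and put
\[
\rho_0:=\rho^s-(s^d-1)|\Omega_*|\,\chi .
\]
For $s$ close to $1$, this profile satisfies the assumptions of Theorem~\ref{th:stab}. Its wetted area is $s^{d-1}\cH(B_{\rho_*})$. Along the solution, the wetted area $\int_MN_{\tilde\rho(t)}\cdot e_d\,\d\mu$ converges to $\cH(B_{\rho_*})$. Choosing $s<1$ and $s>1$ gives the two cases.

\medskip\noindent\textbf{Proof of (ii).}
Now $p\ge2$, so $\|u(t)\|_{H^1}$ is bounded by an integrable function of time. Near $\partial M$ we use coordinates $\omega=(\omega',y)$ with $\omega'\in\partial M$ and $y=\operatorname{dist}(\omega,\partial M)$. Put
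\[
U(\omega',y,s):=u\big(t,\Lambda(\omega,\rho(t,\omega)-s)\big)\qquad\text{for small }y,s>0 .
\]
This change of variables is bi-Lipschitz, uniformly in $t$, and $U=0$ on $\{y=0\}$. The trace and Poincar\'e inequalities on the square $(0,\eps)^2$ give
\[
\frac1\eps\int_0^\eps|U(\omega',y,0)|\,\d y\le C\Big(\int_{(0,\eps)^2}|\nabla_{y,s}U|^2\,\d y\,\d s\Big)^{1/2},
\]
where $C$ is independent of $\eps$ by scaling. We integrate in $\omega'$ and use \eqref{kin} to obtain
\[
\frac1\eps\int_{\{y<\eps\}}|\partial_t\rho|\,\d\mu\le C\|\nabla u(t)\|_{L^2(\{x\in\Omega(t):\,\operatorname{dist}(x,\partial\Gamma(t))<C\eps\})}.
\]
The right-hand side tends to zero as $\eps\downarrow0$ for almost every $t$, and it has an integrable majorant. Integrating in time and letting $\eps\downarrow0$, we find $\int_{\partial M}|\rho(t_2)-\rho(t_1)|=0$ for all $t_1,t_2$. So the contact line does not move.
\end{proof}

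\end{document}
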